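# The knapsack walk mixes in nearly quadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the single-flip random walk on the solutions of any 0–1 knapsack instance with $n$ items mixes in $n^2(\log n)^{O(1)}$ steps. Up to logarithms, this closes the gap between the upper bound $O(n^{9/2+\eta})$ and the lower bound $\widetilde\Omega(n^2)$ of Morris and Sinclair. For any fixed number $d$ of knapsack constraints, we show that the worst-case relaxation time is $n^{d+1}$ up to logarithms. The proof compares the uniform distribution with the rounded optimum of a linear program with independent random profits.

## 1. Introduction

Fix $d\ge1$, weights $w_1,\dots,w_n\in\mathbb R_+^d$ and a capacity $b\in\mathbb R_+^d$. Write $w(z)=\sum_{i\in z}w_i$ and
$$\Omega=\{z\subseteq[n]:w(z)\le b\}.$$
Vector inequalities are coordinatewise. The *knapsack walk* holds with probability $1/2$. Otherwise it picks a uniform item and inserts or deletes it, provided the result is in $\Omega$. It is reversible for the uniform distribution $\pi$ on $\Omega$. Let $t_{\rm rel}$ be its inverse spectral gap, and let $t_{\rm mix}(\varepsilon)$ be its total-variation mixing time from the worst start.

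### Previous results

For $d=1$, Dyer, Frieze, Kannan, Kapoor, Perkovic and Vazirani [4] obtained a subexponential bound. Morris and Sinclair [12] proved $t_{\rm mix}=O(n^{9/2+\eta})$ for every $\eta>0$, and gave a lower bound $\widetilde\Omega(n^2)$. For fixed $d$ they obtained a polynomial bound whose exponent grows exponentially with $d$.

A preprint of Kayibi, Pirzada and Rutherford [10] claims $O(n^3)$ for $d=1$. We do not use that claim, and Theorem 1 improves on it too. Fei and Ferreira Pinto [5] record closing the gap to $\widetilde\Omega(n^2)$ as an open problem. The recent fast algorithms for counting knapsack solutions, such as [2], use other methods and give no bound for the walk.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for $d=1$, every instance with $n\ge3$ and every $\varepsilon\le1/4$,
$$t_{\rm mix}(\varepsilon)\le Cn^2(\log n)^C\log(1/\varepsilon).$$
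The inverse log-Sobolev constant is at most $Cn^2(\log n)^C$.

By complementing coordinates, Theorem 1 covers the intersection of the cube with any halfspace.

**Theorem 2.** For every $d$ there are $c_d,C_d>0$ such that every instance with $n\ge 3$ satisfies
$$t_{\rm rel}\le C_d\,n^{d+1}(\log n)^{C_d},$$
and for all large $n$ some instance has $t_{\rm rel}\ge c_d\,n^{d+1}/\log n$.

For $d\ge2$, this places the worst-case mixing time between $\widetilde\Omega(n^{d+1})$ and $\widetilde O(n^{d+2})$. We do not close that remaining gap, and we do not optimize the logarithms.

### The method

Gudmundsson and Hult [6] study the Gibbs sampler for independent variables conditioned on a large sum. Their key idea is to pair the conditional law, whose normalizing constant is unknown, with an explicit reference law, and to control the density ratio between the two. They prove uniform ergodicity using a constraint-preserving path of single-site updates.

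The knapsack walk is a random-scan sampler of this kind. The variables are $w_i(1-x_i)$ with fair bits $x_i$, conditioned to have sum at least $\sum_iw_i-b$. Our bound on its mixing rate resembles their analysis in using a reference law and constraint-preserving paths.

Our reference law comes from giving the items independent random profits, solving the fractional knapsack program, and rounding down. Its atoms are at most about $n^dm$, for an explicit number $m$. In the other direction, every $z\in\Omega$ has its own event of probability about $m$, on which $z$ can be joined cheaply to the output. Changing one profit moves the output along a feasible path. Inequalities for independent variables therefore transfer to $\Omega$, and $m$ cancels.

The proof draws on several ideas:

- Random objectives are used in perturb-and-MAP [8, 13].
- Exponential tilting is used for knapsack counting in [2], following Jin, Park and Saha.
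- Lemma 4 is in the spirit of the smoothed analysis of the shadow-vertex method [15].
- Transferring inequalities from product measures to conditioned ones appears in [1].

## 2. Preliminaries

Write $z+i$ and $z-i$ for insertion and deletion. For $f:\Omega\to\mathbb R$ put
$$D_i=\sum_{z\not\ni i,\ z+i\in\Omega}\big(f(z+i)-f(z)\big)^2,\qquad D=\sum_iD_i .$$
The Dirichlet form of the walk is $\mathcal E(f,f)=D/(2n|\Omega|)$.

Let $\ell=\log n$. Constants in $O(\cdot)$ and $\Theta(\cdot)$ depend only on $d$. We write $A\lesssim B$ if $A\le C\ell^CB$ with $C=C(d)$. We shall prove
$$|\Omega|\operatorname{Var}_\pi f\lesssim n^dD, \tag{P}$$
$$|\Omega|\operatorname{Ent}_\pi(f^2)\lesssim nD\qquad(d=1). \tag{LS}$$
In these inequalities $n$ need only be an upper bound on the number of items. So we assume that $n$ is large in terms of $d$.

We use four standard facts.

* **Efron–Stein.** If $G$ is a function of independent variables and $G^{(i)}$ does not depend on the $i$th one, then $\operatorname{Var}G\le\sum_i\mathbb E(G-G^{(i)})^2$.
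* **Product log-Sobolev inequality** [3]. For independent bits with means $1/(1+e^{a_i})$, where $0\le a_i\le\Lambda$,
$$\operatorname{Ent}(g^2)\le(\Lambda+2)\sum_i\mathbb E\operatorname{Var}_ig. \tag{1}$$
This follows by tensorization, since the optimal one-bit constant is $a/\tanh(a/2)\le a+2$.
* **Rothaus's lemma** [14]. $\operatorname{Ent}(f^2)\le\operatorname{Ent}((f-\mathbb Ef)^2)+2\operatorname{Var}f$.
* **Mixing bounds** [3, 11]. For a lazy reversible chain with uniform stationary law,
$$(t_{\rm rel}-1)\log\tfrac1{2\varepsilon}\le t_{\rm mix}(\varepsilon)\le \lceil t_{\rm rel}\log(|\Omega|/\varepsilon)\rceil.$$
If $\operatorname{Ent}(f^2)\le T\,\mathcal E(f,f)$ for all $f$, then $t_{\rm mix}(\varepsilon)=O\big(T[\log(2+\log|\Omega|)+\log(1/\varepsilon)]\big)$.

Since $|\Omega|\le2^n$, (P) and (LS) imply the upper bounds in both theorems.

## 3. The reference law

### Normalization

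For a vector $v$, let $|v|$ be its $\ell_1$ norm. Let $\mathbf e_1,\dots,\mathbf e_d$ be the unit vectors and $\mathbf 1$ their sum.

Discard all items with $w_i\not\le b$. If $b_r=0$, all remaining weights vanish in coordinate $r$, and we set $b_r=1$. The function
$$\theta\mapsto\theta\cdot b+\sum_i\log(1+e^{-\theta\cdot w_i})-2\sum_r\log\theta_r$$
attains its minimum on $(0,\infty)^d$. Rescale the constraints so that the minimizer is $\mathbf 1$. Then
$$b=2\cdot\mathbf 1+\sum_ip_iw_i,\qquad p_i=\frac1{1+e^{|w_i|}}. \tag{2}$$
In particular $b\ge2\cdot\mathbf 1$ and $|b|\le 2d+n/e\le n$.

Put $\Lambda=\ell^3$. Call an item *light* if $|w_i|\le\Lambda$, and *heavy* otherwise. Define
$$Z(\theta)=\prod_{i\text{ light}}(1+e^{-\theta\cdot w_i}),\qquad m(\theta)=\frac{e^{-\theta\cdot b}}{Z(\theta)},\qquad m=m(\mathbf 1).$$
We have $\sum_{\rm heavy}p_i|w_i|\le n\Lambda e^{-\Lambda}\le1$. So (2) gives $-\nabla\log m(\mathbf 1)\in[2,3]^d$. Since $\log m(\cdot)$ is concave,
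$$m(\theta)\le e^{3d}\,m\,e^{-2|\theta|}\qquad(\theta\ge0). \tag{3}$$

### Dummy items

For each $r\in[d]$ and each integer $0\le k\le\log_2b_r$, add a *dummy* item of weight $2^k\mathbf e_r$. The original items are called *real*. Heavy items and dummies together are called *special*; dummies never count as light. There are at most $2n$ items in all, each of norm at most $n$. Put $D_i=0$ for dummies.

Distinct sets of dummies have distinct weights in $\mathbb Z_+^d$. For $z\in\Omega$, let $z^+$ be $z$ together with the set of dummies of weight $\lfloor b-w(z)\rfloor$. Then $w(z^+)$ lies in the box
$$Q=b-[0,1]^d\subseteq[1,\infty)^d .$$

### Random profits

Give the items independent profits $L_i$.

* For light $i$, $L_i$ is logistic: $\mathbb P(L_i\ge x)=e^{-x}/(1+e^{-x})$.
* For special $i$, with probability $e^{-|w_i|}$ let $L_i$ be $|w_i|$ plus an exponential variable of rate 2. Otherwise $L_i=-\infty$, and the item is *absent*.

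For special $i$ and every $\theta$,
$$\mathbb P(L_i\ge\theta\cdot w_i)=e^{-\theta\cdot w_i}\,e^{-|(\theta-\mathbf 1)\cdot w_i|}. \tag{4}$$
For every item, the density of $L_i$ at $x\in\mathbb R$ is at most $2\,\mathbb P(L_i\ge x)$.

Let $X=\{i:L_i>|w_i|\}$, and let $X_{\rm sp}$ be its special part. Special items have $|w_i|\ge1$ and $\sum_{\rm special}e^{-|w_i|}\le d+1$. Hence $\prod_{\rm special}(1-e^{-|w_i|})=\Theta(1)$. For every set $S$ of special items and every $z\in\Omega$, it follows that
$$\mathbb P(X_{\rm sp}=S)=\Theta(e^{-|w(S)|}),\qquad \mathbb P(X=z^+)=\Theta(m). \tag{5}$$

### The linear program

Fix a set $\mathcal I$ of *allowed* items. For $c\in\mathbb R_+^d$, consider the following program over the allowed items that are not absent:
$$\text{maximize }\sum_iL_iy_i\quad\text{subject to}\quad\sum_iy_iw_i\le c,\quad0\le y_i\le1 .$$

A *basis* is a pair $\beta=(J,R)$, where $J$ is a set of items, $R\subseteq[d]$, $|J|=|R|$, and the matrix $W_\beta=(w_{j,r})_{r\in R,j\in J}$ is invertible. The empty pair is a basis, with determinant 1. The number of bases is $N=O(n^d)$.

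Suppose the items of $J$ are allowed and not absent. Let $\theta_\beta\in\mathbb R^d$ be the vector that vanishes off $R$ and satisfies $\theta_\beta\cdot w_j=L_j$ for $j\in J$. Call $\beta$ *active* if moreover $\theta_\beta\ge0$. For active $\beta$, let
$$A_\beta=\{i\in\mathcal I\setminus J:L_i>\theta_\beta\cdot w_i\},$$
let $z_\beta$ be the set of real items in $A_\beta$, and define the *cell*
$$\Pi_\beta=\Big\{w(A_\beta)+\sum_{j\in J}y_jw_j+\sum_{r\notin R}s_r\mathbf e_r:\ y_j\in[0,1],\ s_r\ge0\Big\}.$$
The $d$ numbers $y_j,s_r$ are affine coordinates on $\mathbb R^d$.

Almost surely, every active basis has $\theta_{\beta,r}>0$ for $r\in R$ and $L_i\ne\theta_\beta\cdot w_i$ for $i\notin J$. We work on this event.

The cells cover $\mathbb R_+^d$, because a feasible bounded linear program has a basis that is both primal and dual feasible. For $c\in\Pi_\beta$, complementary slackness shows that the optimum is unique. It equals 1 on $A_\beta$, the coordinates $y_j$ of $c$ on $J$, and 0 elsewhere. The optimal value is
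$$\operatorname{Val}(c)=\theta_\beta\cdot c+\sum_{i\in\mathcal I}(L_i-\theta_\beta\cdot w_i)_+ . \tag{6}$$

Let $\Phi_{\mathcal I}(c)$ be the set of real items with $y_i=1$ in the optimum. It belongs to $\Omega$ whenever $0\le c\le b$.

From now on $\mathbf c$ is uniform on $Q$ and independent of $L$. Define
$$G_{\mathcal I}(L)=\mathbb E_{\mathbf c}\,f(\Phi_{\mathcal I}(\mathbf c)).$$
We omit $\mathcal I$ when all items are allowed. The reference law is the law of $\Phi(\mathbf c)$.

## 4. Two estimates for cells

For $u\in\mathbb R^d$ let $\sigma_\beta(u)=\|W_\beta^{-1}u_R\|_\infty$, with value 0 for the empty basis. This is the largest speed of a coordinate $y_j$ when the capacity moves with velocity $u$. The speed can be arbitrarily large, but the next lemma shows that fast cells are proportionally unlikely.

**Lemma 3.** Fix $z\in\Omega$ and a basis $\beta=(J,R)$.

(a) Suppose all light items are allowed. Let $E$ be the event that $\beta$ is active, $z_\beta=z$, and $\Pi_\beta$ contains a point $\ge b-\mathbf 1$. Then
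$$\mathbb P(E)\Big(1+\sum_r\sigma_\beta(\mathbf e_r)\Big)\lesssim m .$$

(b) Suppose item $i$ is not allowed, and all light items other than $i$ are allowed. Fix $a\in[0,1]$. Let $E$ be the event that $\beta$ is active, $z_\beta=z$, $L_i\ge\theta_\beta\cdot w_i$, and $\Pi_\beta$ contains a point $\ge b-\mathbf 1-(1-a)w_i$. Then
$$\mathbb P(E)\,(1+\sigma_\beta(w_i))\lesssim m\delta,$$
where $\delta=1$ for light $i$ and $\delta=e^{-a|w_i|/2}$ for special $i$.

*Proof.* We treat both parts together. In (a), read $w_i=0$ and $\delta=1$, and omit the factors belonging to $i$. We may assume that $z$ and $J$ are disjoint subsets of $\mathcal I$, since otherwise $E$ is empty. Put $v=w(z)+w(J)+w_i$.

Split $E$ according to the total weight $k\in\mathbb Z_+^d$ of the dummies in $A_\beta$. The condition on $\Pi_\beta$ forces
$$v_r+k_r\ge b_r-1+aw_{i,r}\qquad(r\in R). \tag{7}$$

Change variables from $(L_j)_{j\in J}$ to $\theta=\theta_\beta\in\mathbb R_+^R$. The Jacobian is $|\det W_\beta|$. (If $R=\emptyset$, integration means evaluation at $\theta=0$.) Given $\theta$ and $k$, the event prescribes, for every other allowed item $j$ and for $j=i$, the side of $\theta\cdot w_j$ on which $L_j$ lies. By independence, (4) and the density bound, the integrand is at most
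$$2^d\,\frac{e^{-\theta\cdot(v+k)}}{Z(\theta)}\prod_{r=1}^de^{-|\theta_r-1|k_r}\prod_{\substack{j\in J\cup\{i\}\\ j\text{ special}}}e^{-|(\theta-\mathbf 1)\cdot w_j|}.$$

Now sum over $k$. Since $\theta_r+|\theta_r-1|\ge1$, the sum over each $k_r$ is at most twice its first term. Use (7) for $r\in R$, use $\theta_r=0$ for $r\notin R$, and then apply (3). This gives
$$\mathbb P(E)\le O(m)\,|\det W_\beta|\int_{\mathbb R_+^R}e^{-|\theta|}\,e^{-a\theta\cdot w_i}\prod_{\substack{j\in J\cup\{i\}\\ j\text{ special}}}e^{-|(\theta-\mathbf 1)\cdot w_j|}\,d\theta .$$

Put $\gamma=1/((d+1)\Lambda)$. Let $u=w_i$ in (b), and let $u$ be any $\mathbf e_r$ in (a). We bound the factors in the integrand as follows.

* For special $i$, we have $e^{-a\theta\cdot w_i}e^{-|(\theta-\mathbf 1)\cdot w_i|/2}\le\delta$.
* A vector $x$ with $|x|\le\Lambda$ satisfies $|(\theta-\mathbf 1)\cdot x|\le\Lambda(|\theta|+1)$. So $e^{-|\theta|-1}$ is at most the product of $e^{-\gamma|(\theta-\mathbf 1)\cdot x|}$ over any $d+1$ or fewer such vectors.

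Therefore
$$\mathbb P(E)\le O(m\delta)\,|\det W_\beta|\,I,\qquad I=\int_{\mathbb R^R}e^{-\gamma|(\theta-\mathbf 1)\cdot u|}\prod_{j\in J}e^{-\gamma|(\theta-\mathbf 1)\cdot w_j|}\,d\theta .$$

Let $M$ be any nonzero $|R|\times|R|$ minor of $[W_\beta\ \ u_R]$. Keep only the factors of the integrand that correspond to its columns, and change variables linearly. This gives $|M|\,I\le(2/\gamma)^{d}\lesssim1$.

By Cramer's rule, each of $|\det W_\beta|$ and $|\det W_\beta|\sigma_\beta(u)$ is either zero or the absolute value of such a minor. The lemma follows. ∎

Almost surely $\mathbf c$ lies in the interior of a cell. Summing (a) over bases therefore shows that, if all light items are allowed,
$$\mathbb P(\Phi_{\mathcal I}(\mathbf c)=z)\lesssim n^dm\qquad(z\in\Omega). \tag{8}$$

For $z\in\Omega$ and $\beta=(J,R)$, let $\Delta(z,\beta)$ be the sum of $(f(z+j)-f(z))^2$ over the real $j\in J\setminus z$ with $z+j\in\Omega$. Each item lies in $O(n^{d-1})$ bases, so
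$$\sum_{z\in\Omega}\sum_\beta\Delta(z,\beta)=O(n^{d-1})\,D. \tag{9}$$

Next we follow $\Phi_{\mathcal I}$ along a random segment $c(t)=c(0)+tu\le b$, $t\in[0,1]$. For $0<\tau\le1$, call the segment *$\tau$-spread* if the following hold.

1. $|u|\le d\tau$, and for each fixed hyperplane the segment is almost surely not contained in it.
2. If $d\ge2$, then for each fixed affine subspace $H$ of codimension 2 and each $\eta>0$, the segment comes within distance $\eta$ of $H$ with probability $O(\eta/\tau)$.

We need two examples. Both use the fact that $\mathbf c$ lies within distance $\eta$ of a fixed hyperplane with probability $O(\eta)$.

* *Translates.* For fixed $x$ and fixed $u\neq0$ with $|u|\le1$, the segment $\mathbf c+x+tu$ is 1-spread, provided it stays below $b$. To see this, use a hyperplane containing $H+\mathbb Ru$.
* *Rays.* For fixed $c_0\in Q$ and $\tau\le1/2$, the segment $c_0+\tau(1+t)(\mathbf c-c_0)$ is $\tau$-spread. If it comes within $\eta$ of $H$, then $\mathbf c$ is within $\eta/\tau$ of a fixed hyperplane containing $H$ and $c_0$.

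Say that $\beta$ is *crossed* during a time interval if $c(t)\in\Pi_\beta$ on a subinterval of positive length.

**Lemma 4.** Fix $L$ and $\mathcal I$. Take a $\tau$-spread segment with deterministic bounds $\sigma_\beta(u)\le\bar\sigma_\beta$. If $d=1$, put $K=1$. If $d\ge2$, let $K\ge1$ bound the norms of all allowed weights. Then there are random variables $\omega_\beta\ge0$ with
$$\mathbb E\,\omega_\beta\lesssim1+K\bar\sigma_\beta/\tau$$
such that, almost surely, for all $t'<t''$ with $c(t'),c(t'')\ge0$,
$$\big(f(\Phi_{\mathcal I}(c(t')))-f(\Phi_{\mathcal I}(c(t'')))\big)^2\le16\sum_{\beta\text{ crossed during }[t',t'']}\omega_\beta\,\Delta(z_\beta,\beta).$$

*Proof.* Let $T_\beta=\{t\in[0,1]:c(t)\in\Pi_\beta\}$, an interval of length $|T_\beta|$. Put $\omega_\beta=0$ if $|T_\beta|=0$. Otherwise put $\omega_\beta=1$ if $T_\beta$ contains 0 or 1, and $\omega_\beta=(|T_\beta|+1/N)^{-1}$ if it does not.

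Distinct cells have disjoint interiors, since at an interior point the unique optimum determines $J$ and $R$. By property 1, the intervals of positive length therefore have disjoint interiors. Summing over them gives $\sum1/\omega_\beta\le4$.

Almost surely, at each time in $T_\beta$ at most one coordinate of the cell is at a bound. This is trivial for $d=1$ and follows from property 2 otherwise. So on $T_\beta$ the set $\Phi_{\mathcal I}(c(t))$ is either $z_\beta$ or a feasible set $z_\beta+j$ with $j\in J$. The oscillation of $f(\Phi_{\mathcal I}(c(t)))$ on $T_\beta$ is thus at most $2\sqrt{\Delta(z_\beta,\beta)}$. The crossed intervals cover $[t',t'']$, and Cauchy–Schwarz gives the stated inequality.

It remains to bound $\mathbb E\,\omega_\beta$. Suppose $T_\beta\subset(0,1)$ has positive length. At each of its endpoints some coordinate is at a bound.

If it is the same coordinate at both endpoints, then by property 1 it is a coordinate $y_j$ that runs through all of $[0,1]$. In that case $\omega_\beta\le\bar\sigma_\beta$.

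Otherwise $d\ge2$, and two different coordinates are involved. Each $y_j$ has speed at most $\bar\sigma_\beta$, and each $s_r$ has speed at most $d(\tau+K\bar\sigma_\beta)$. Suppose $|T_\beta|\le\eta$. At the first endpoint, move the second coordinate alone to its bound. This displaces the point by at most $\eta d(\tau+K\bar\sigma_\beta)$, and puts it on one of $O(1)$ fixed subspaces of codimension 2.

By property 2, this second case occurs with $|T_\beta|\le\eta$ with probability $O(\eta(1+K\bar\sigma_\beta/\tau))$. Its contribution to $\mathbb E\,\omega_\beta$ is therefore at most
$$1+O(1+K\bar\sigma_\beta/\tau)\int_0^1\frac{\eta\,d\eta}{(\eta+1/N)^2}\lesssim1+K\bar\sigma_\beta/\tau .\qquad∎$$

## 5. Proof of the Poincaré inequality

We first bound the effect of a single item.

**Lemma 5.** Suppose $i\notin\mathcal I$ and $\mathcal I+i$ contains all light items. If $d\ge2$, suppose also that $|w_j|\le\max(\Lambda,|w_i|)$ for all $j\in\mathcal I$. Then
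$$\mathbb E(G_{\mathcal I+i}-G_{\mathcal I})^2\lesssim m\,(n^{d-1}D+n^dD_i).$$

*Proof.* By Jensen's inequality it suffices to bound $\mathbb E\big(f(\Phi_{\mathcal I+i}(\mathbf c))-f(\Phi_{\mathcal I}(\mathbf c))\big)^2$.

Let $t^*$ be the optimal value of $y_i$ in the program for $\mathcal I+i$, with $t^*=0$ if $i$ is absent. The other variables solve the program for $\mathcal I$ at capacity $\mathbf c-t^*w_i$. Hence $\Phi_{\mathcal I+i}(\mathbf c)$ equals $\Phi_{\mathcal I}(\mathbf c-t^*w_i)$, except that it may also contain $i$. By (8), this extra insertion contributes $\lesssim mn^dD_i$.

It remains to bound the increment of $f(\Phi_{\mathcal I}(\mathbf c-tw_i))$ over $t\in[0,t^*]$. We may assume $w_i\ne0$ and $t^*>0$. The function $t\mapsto tL_i+\operatorname{Val}(\mathbf c-tw_i)$ is concave and is maximized at $t^*$. By (6), every basis crossed during $[0,t^*]$ therefore satisfies $L_i\ge\theta_\beta\cdot w_i$.

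Let $q=\lceil|w_i|\rceil$. For $0\le k<q$, let $\xi_k$ be the increment over
$$[0,t^*]\cap\big[1-\tfrac{k+1}q,\ 1-\tfrac kq\big].$$
The second interval gives a translate with velocity $u=-w_i/q$. Apply Lemma 4 to it conditionally on $L$, with $\tau=1$, $\bar\sigma_\beta=\sigma_\beta(w_i)/q$ and $K\le\Lambda q$. We get $\mathbb E_{\mathbf c}\,\omega_\beta\lesssim1+\sigma_\beta(w_i)$.

A basis contributing to $\xi_k$ satisfies the event of Lemma 3(b) with $z=z_\beta$ and $a=k/q$. That event depends only on $L$. So Lemma 3(b) and (9) give
$$\mathbb E\xi_k^2\lesssim m\,\delta_k\,n^{d-1}D .$$
For light $i$ we have $\delta_k=1$ and $q\le\Lambda+1$. For special $i$ we have $|w_i|/q\ge1/2$, so $\delta_k\le e^{-k/4}$. In both cases $\sum_k\sqrt{\delta_k}\lesssim1$, and Minkowski's inequality completes the proof. ∎

**Lemma 6.** $\operatorname{Var}G\lesssim mn^dD$.

*Proof.* List the special items as $i_1,\dots,i_s$ in nondecreasing order of norm. Let $G_k=G_{\mathcal I}$ where $\mathcal I$ consists of the light items and $i_1,\dots,i_k$. Then $G_s=G$. Efron–Stein and Lemma 5 give $\operatorname{Var}G_0\lesssim mn^dD$.

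Let $N_k$ count the items among $i_{k+1},\dots,i_s$ that are not absent. The difference $G_k-G_{k-1}$ vanishes if $i_k$ is absent, and the sum of $2^{-N_k}$ over the remaining $k$ is at most 2. By Cauchy–Schwarz,
$$(G-G_0)^2\le2\sum_k2^{N_k}(G_k-G_{k-1})^2 .$$
Here $N_k$ is independent of $G_k-G_{k-1}$, and $\mathbb E2^{N_k}\le\prod_{\rm special}(1+e^{-|w_i|})\le e^{d+1}$. Lemma 5 applies to each difference and gives $\mathbb E(G-G_0)^2\lesssim mn^dD$. ∎

Next we show that $G$ recovers $f(z)$ on the event $X=z^+$.

**Lemma 7.** If $d=1$, then
$$\sum_{z\in\Omega}\mathbb E\big[(f(z)-G)^2;\ X=z^+\big]\lesssim mD. \tag{10}$$
For every $d$ there is an event $\mathcal G$, determined by $L$, such that $\mathbb P(\mathcal G\mid X=z^+)\ge1/2$ for all $z\in\Omega$ and
$$\sum_{z\in\Omega}\mathbb E\big[(f(z)-G)^2;\ X=z^+,\ \mathcal G\big]\lesssim mn^dD. \tag{11}$$

*Proof.* The events $\{X=z^+\}$ are disjoint. On such an event put $c_0=w(z^+)\in Q$. The dual vector $\mathbf 1$ certifies that the indicator of $z^+$ is optimal at capacity $c_0$. Hence $\Phi(c_0)=z$.

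By Jensen's inequality it suffices to bound the mean squared increment of $f\circ\Phi$ along
$$c(t)=c_0+t(\mathbf c-c_0),\qquad0\le t\le1.$$
This segment lies in $Q$, so every crossed basis satisfies the event of Lemma 3(a).

If $d=1$, the segment is 1-spread given $L$, and we can take $\bar\sigma_\beta=\sigma_\beta(\mathbf e_1)$. Lemma 4, Lemma 3(a) and (9) give (10). Then (11) holds with $\mathcal G$ the whole space.

Now let $d\ge2$. Let $\mathcal G$ be the event that

* $\sum_j(L_j)_+\le n^3$, and
* no active basis has both $|\det W_\beta|\le n^{-5d}$ and $|\theta_\beta|\le n^3$.

Given $X=z^+$, the profits are independent. Those that are finite have densities at most 2, and $\mathbb E[(L_j)_+\mid X]\le|w_j|+2$. By Markov's inequality, the first condition fails with conditional probability $O(1/n)$.

For a given basis, failure of the second condition confines $(L_j)_{j\in J}$ to a set of volume at most $n^{-5d}n^{3d}$. So the second condition fails with conditional probability $O(Nn^{-2d})$. Hence $\mathbb P(\mathcal G\mid X=z^+)\ge1/2$.

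Let $t_0$ be the power of 2 in $[n^{-6d}/2,\,n^{-6d})$. We split the segment at time $t_0$.

*The interval $[0,t_0]$.* Some cell $\Pi_\beta$ contains $c(t)$ for all sufficiently small $t\ge0$. On $\mathcal G$, (6) and $c_0\ge\mathbf 1$ give $|\theta_\beta|\le\operatorname{Val}(c_0)\le n^3$. Thus $|\det W_\beta|>n^{-5d}$. By Cramer's rule and Hadamard's inequality, $\sigma_\beta(\mathbf c-c_0)\le n^{6d}$.

At $t=0$, each $y_j$ is 0 or 1 and each $s_r$ is 0. These coordinates are affine in $t$ and initially respect their bounds. Up to time $t_0$, each $y_j$ moves by less than 1. So the segment stays in $\Pi_\beta$ until $t_0$, and no $y_j$ rises from 0 to 1. Consequently $\Phi(c(t_0))$ is obtained from $z$ by deleting at most $d$ items.

Delete these items one at a time. A given edge of $\Omega$ can be used in this way by only $O(n^{d-1})$ sets $z$. By (5), this interval contributes $O(mn^{d-1}D)$.

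*The interval $[t_0,1]$.* Divide it into $O(\ell)$ intervals $[\tau,2\tau]$. Given $L$, each is a $\tau$-spread ray. Apply Lemma 4 with $K=n$ and $\bar\sigma_\beta=\tau\sum_r\sigma_\beta(\mathbf e_r)$. By Lemma 3(a) and (9), each interval contributes $\lesssim n\cdot m\cdot n^{d-1}D$. Minkowski's inequality now gives (11). ∎

**Proof of (P).** By (5) and Lemmas 6 and 7,
$$\begin{aligned}
m\sum_{z\in\Omega}(f(z)-\mathbb EG)^2&\lesssim\sum_z\mathbb E\big[(f(z)-\mathbb EG)^2;X=z^+,\mathcal G\big]\\
&\le2\sum_z\mathbb E\big[(f(z)-G)^2;X=z^+,\mathcal G\big]+2\operatorname{Var}G\ \lesssim\ mn^dD .
\end{aligned}$$
Cancel $m$. ∎

## 6. Proof of the log-Sobolev inequality

Throughout this section $d=1$. Inequality (1) will control the light items. The special items need a separate estimate.

For $z\in\Omega$ let
$$s(z)=b-w(z),\qquad U(z)=b-\sum_{i\in z,\ i\text{ light}}w_i .$$
Thus $U$ is the slack plus the weight of the heavy items, and $0\le s\le U\le n$.

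**Lemma 8.** $\displaystyle\sum_\Omega Uf^2\lesssim nD+\sum_\Omega f^2$.

*Proof.* Call a real item *small* if $w_j\le3\ell$. Small items are light. Put
$$V=\sum_{j\text{ small}}w_j^2,\qquad \rho(z)=\sum_{j\notin z,\ j\text{ small}}w_j-\sum_{j\in z,\ j\text{ small}}w_j .$$
By (2), $b\le3+\sum_{\rm small}p_jw_j$. For small $j$,
$$1-2p_j=\tanh(w_j/2)\ge\frac{w_j}{w_j+2}\ge\frac{w_j}{4\ell}.$$
The small items of $z$ weigh at most $b-U(z)$. Hence
$$\rho(z)\ge\sum_{\rm small}w_j-2b+2U(z)\ge\frac V{4\ell}+2U(z)-6. \tag{12}$$

Let $\alpha=1/(20\ell)$ and
$$\psi(z)=\exp\big(\alpha(\min\{s(z),\Lambda\}-\Lambda)\big)\le1 .$$
If $s(z)\le3\ell$, then $\psi(z)\le n^{-3}$. This holds in particular whenever some small item outside $z$ does not fit into $z$. Summation by parts therefore gives
$$\sum_\Omega\rho\psi f^2\le\sum_{\substack{j\text{ small},\ j\notin z\\ z+j\in\Omega}}w_j\big[(\psi f^2)(z)-(\psi f^2)(z+j)\big]+\frac{3\ell}{n^2}\sum_\Omega f^2 .$$

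Write $z'=z+j$. We have $f(z)^2-f(z')^2\le2f(z)(f(z)-f(z'))$ and $\psi(z)-\psi(z')\le2\alpha w_j\psi(z')$. So each summand on the right is at most
$$\alpha^{-1}(f(z)-f(z'))^2+\alpha w_j^2(\psi f^2)(z)+2\alpha w_j^2(\psi f^2)(z').$$
These terms sum to at most $20\ell D+3\alpha V\sum_\Omega\psi f^2$. Since $3\alpha\le1/(4\ell)$, (12) yields
$$\sum_\Omega(2U-6)\psi f^2\le20\ell D+\frac{3\ell}{n^2}\sum_\Omega f^2 .$$

If $U\ge6$, then $U\le2U-6$. If $U<6$, then $s<6$ and so $\psi\le n^{-3}$. In both cases $U\psi\le(2U-6)\psi+6n^{-3}$. Since $\psi=1$ where $s\ge\Lambda$,
$$\sum_{s(z)\ge\Lambda}U(z)f(z)^2\le20\ell D+\frac1n\sum_\Omega f^2. \tag{13}$$

A set $z$ with no heavy item either has $s(z)\ge\Lambda$, and is covered by (13), or has $U(z)<\Lambda$.

For every other $z$, choose a heavy item $h\in z$. Then $s(z-h)\ge\Lambda$ and $U(z-h)=U(z)$, so
$$U(z)f(z)^2\le2U(z-h)f(z-h)^2+2n\,(f(z)-f(z-h))^2 .$$
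Each set arises as $z-h$ at most $n$ times, and each edge arises at most once. Summing and applying (13) proves the lemma. ∎

**Proof of (LS).** Normalize $\sum_\Omega f^2=|\Omega|$. Define $g(x)=\mathbb E[G\mid X=x]$, a function of the independent bits of $X$. We record three bounds for $g$.

First, for light $i$ let $G^{(i)}=G_{\mathcal I}$ with every item except $i$ allowed. Then $\mathbb E[G^{(i)}\mid X]$ does not depend on the $i$th bit. Jensen's inequality and Lemma 5 give
$$\sum_{i\text{ light}}\mathbb E\operatorname{Var}_ig\le\sum_{i\text{ light}}\mathbb E(G-G^{(i)})^2\lesssim mnD. \tag{14}$$

Second, (5), (10) and Jensen's inequality give
$$\sum_{z\in\Omega}(f(z)-g(z^+))^2\lesssim D. \tag{15}$$

Third, (5) implies $m|\Omega|=O(1)$. So (8) gives $\mathbb Eg^2\lesssim nm|\Omega|\lesssim n$. Put $a_S=\mathbb E[g^2\mid X_{\rm sp}=S]$, and let $S(z)$ be the special part of $z^+$. Since $w(S(z))\le U(z)$, (5) gives
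$$a_{S(z)}\le\frac{\mathbb Eg^2}{\mathbb P(X_{\rm sp}=S(z))}=O\big(n^2e^{U(z)}\big). \tag{16}$$

We now bound $|\Omega|\operatorname{Ent}_\pi(f^2)=\sum_\Omega f^2\log f^2$ by splitting $\Omega$ in two.

*Points with $|f(z)-g(z^+)|\ge|f(z)|/2$.* Since $f^2\le|\Omega|\le2^n$, here
$$f(z)^2\log f(z)^2\le4n\,(f(z)-g(z^+))^2.$$
By (15), these points contribute $\lesssim nD$.

*The remaining points.* Write $x=g(z^+)^2$ and $a=a_{S(z)}$. Both are positive, and $f(z)^2/4\le x\le4f(z)^2$. As in the Holley–Stroock argument [9], use the function
$$\varphi_a(x)=x\log(x/a)-x+a\ge0,$$
with $\varphi_0(0)=0$. It satisfies $x\max\{\log(x/a),0\}\le\varphi_a(x)+x$. By (16),
$$f(z)^2\log f(z)^2\le f(z)^2\log\frac xa+f(z)^2\log(4a)\le4\varphi_a(x)+\big(U(z)+O(\ell)\big)f(z)^2 .$$
Using (5) and the nonnegativity of $\varphi$, then (1) and (14),
$$m\sum_{z\in\Omega}\varphi_{a_{S(z)}}\big(g(z^+)^2\big)\lesssim\mathbb E\,\varphi_{a_{X_{\rm sp}}}\big(g(X)^2\big)=\mathbb E\operatorname{Ent}(g^2\mid X_{\rm sp})\lesssim mnD .$$

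Combine the two cases with Lemma 8. By homogeneity, every $f$ satisfies
$$|\Omega|\operatorname{Ent}_\pi(f^2)\lesssim nD+\sum_\Omega f^2 .$$
Apply this to $f-\mathbb E_\pi f$. Rothaus's lemma and (P) then give (LS). This proves Theorem 1. ∎

## 7. The lower bound in Theorem 2

For $d=1$, a lower bound of this order, up to logarithms, is in [12]. The following construction works for every $d$.

Let $M=\lfloor n/(2d)\rfloor$, $k=\lceil d\log_2(M+1)\rceil+1$ and $b=k\mathbf 1$. Take $k$ items of weight $\mathbf 1$. For each $r\in[d]$, take a class of $M$ items of weight $k\mathbf e_r$. Pad to $n$ items with items that do not fit.

The feasible sets form two families:

* the nonempty sets of items of weight $\mathbf 1$, of which there are $A=2^k-1$;
* the sets with no item of weight $\mathbf 1$ and at most one item from each class, of which there are $B=(M+1)^d\le A$.

Exactly $k$ edges join the two families, all incident to $\emptyset$. For the indicator $f$ of the first family, $D=k$ and
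$$|\Omega|\operatorname{Var}_\pi f=\frac{AB}{A+B}\ge \frac B2.$$
Hence
$$t_{\rm rel}\ge\frac{2n|\Omega|\operatorname{Var}_\pi f}{D}\ge\frac{nB}{k}\ge c_d\,\frac{n^{d+1}}{\log n}.$$
Together with (P), this proves Theorem 2. For $d=1$ it also shows that the exponent 2 in Theorem 1 cannot be improved. ∎
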